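\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\xcal}{\mathcal X}
\newcommand{\wcal}{\mathcal W}
\newcommand{\hcal}{\mathcal H}
\newcommand{\ical}{\mathcal I}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\reg}{\mathrm{reg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Projective embedding of arbitrary degenerating sequences]{Projective embedding of arbitrary degenerating sequences of K\"ahler--Einstein manifolds of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

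\begin{document}

\begin{abstract}
We describe the limits of the Bergman embeddings of an arbitrary sequence of compact K\"ahler--Einstein manifolds with Ricci curvature $-1$, fixed dimension and bounded volume. The sequence need not lie in a one-parameter family, and its stable limit may have any semi-log canonical singularities. The embeddings subconverge to the Bergman image of the limit space together with rationally chain connected bubbles, whose scales we compute. In dimension at least two the bubbles are not determined by the stable limit, even if it has simple normal crossings. In dimension at least three, one stable limit can give uncountably many Bergman limits. The main tool is a two-sided estimate of the K\"ahler--Einstein volume form which is uniform over bases of any dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article continues the study of Bergman embeddings of collapsing K\"ahler--Einstein manifolds carried out by J.~Sun in \cite{Sun1,Sun2,Sun3}.

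Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ with $\mathrm{Ric}(\omega)=-\omega$. The volume form $\omega^n$ defines an $L^2$ inner product on $H^0(X,kK_X)$, and for large $k$ an orthonormal basis defines a \emph{Bergman embedding} of $X$. The problem is to find the limits of these embeddings along a degenerating sequence. Sun treated sequences of curves in \cite{Sun1}. In higher dimension he proved the following theorem, building on \cite{Sun2} and on metric estimates of Tian, Leung--Lu, Ruan and Y.~Zhang.

\begin{theorem}[\cite{Sun3}]\label{thm-sun}
Consider a family of canonically polarized manifolds over a punctured disc. Suppose it extends over the disc with smooth total space and with a simple normal crossing central fibre $X_0$, where $K_{X_0}$ is ample. For large $k$, every sequence $t\to0$ has a subsequence along which the images of suitable Bergman embeddings converge. The limit consists of the Bergman images of the components of $X_0$ and, over each intersection of $l+1\ge2$ components, of $l+1$ bundles with fibre $(\PP^1)^l$.
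\end{theorem}

We remove the hypotheses on the singularities and on the number of parameters. The second removal changes the answer. A general sequence approaches different boundary strata of the moduli space at incomparable speeds, and this creates bubbles that no one-parameter family produces.

A \emph{stable family} $\pi:\xcal\to B$ is a flat projective family of $n$-dimensional semi-log canonical varieties with ample canonical class, such that the reflexive powers of $\omega_{\xcal/B}$ are flat and commute with base change. We assume that $B$ is an irreducible quasi-projective variety and that some fibre $X_b$ is smooth. Fix $o\in B$ and write $X_0$ for its fibre. We consider sequences $b_u\to o$ with $X_{b_u}$ smooth. The moduli space of stable varieties of given dimension and volume is projective and has a finite cover carrying a family \cite{KolF,Kol90}. Hence \emph{every} sequence of $n$-dimensional compact K\"ahler--Einstein manifolds with $\mathrm{Ric}=-\omega$ and bounded volume has a subsequence of this form.

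Let $\omega_b$ be the K\"ahler--Einstein metric of a smooth fibre, and let $\hcal_{b,k}$ be $H^0(X_b,kK_{X_b})$ with its $L^2$ product. Let $\hcal_{0,k}$ be the space of holomorphic $k$-canonical forms on $X_0^{\reg}$ that are square integrable for the K\"ahler--Einstein metric of Berman--Guenancia \cite{BG}.

For a fibre $X$, choose a resolution $f:W\to X$ of its normalization such that $f^*K_X=K_W+\Gamma$, where $\Gamma$ has simple normal crossing support. A \emph{crepant stratum} is a component of $W$, or of an intersection of divisors of coefficient one in $\Gamma$. The images of the crepant strata are the \emph{strata} of $X$. They are its irreducible components and its log canonical centres. For $x\in X$ put
\[
c(x)=\max_F\codim_Xf(F),\qquad l(x)=\max_F\codim_WF,
\]
where $F$ runs over the crepant strata with $x\in f(F)$. These numbers do not depend on $W$ \cite{KolS}, and they vanish exactly at the klt points. At a normal crossing point with $j+1$ branches, $c=l=j$. At the vertex of a cone over a Calabi--Yau manifold, $c=n$ and $l=1$.

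We will see that $\{c\ge j\}$ and $\{l\ge j\}$ are Zariski closed in $\xcal$. For a closed set $S$ let $\tau_S=\max\{1,-\log\dist(\cdot,S)\}$, with the distance taken in a projective embedding and $\tau_\emptyset=1$. Define
\[
\tau^c_j=\tau_{\{c\ge j\}},\qquad \tau^l_j=\tau_{\{l\ge j\}},\qquad
\tau^c=\prod_{j=1}^n\tau^c_j,\qquad \tau^l=\prod_{j=1}^n\tau^l_j .
\]

Let $Z$ be a stratum of $X_0$, let $\partial Z$ be the union of the strata properly contained in it, and put
\[
Z^\circ=Z\setminus\partial Z,\qquad H_Z=H^0\big(Z,\ical_{\partial Z}\otimes kK_{X_0}\big).
\]
Choose an open set $U_Z\Subset\xcal$ which meets $Z$ and whose closure meets only those strata of $X_0$ that contain $Z$. The \emph{weight} of $Z$ is
\begin{equation}\label{e-weight}
\Lambda_Z(b)=\sup_{X_b\cap U_Z}(\tau^c)^{k-1}(\tau^l)^k .
\end{equation}
Only its order of magnitude as $b\to o$ matters, and it may be replaced by any comparable quantity. If $Z$ is a component of $X_0$, the weight is bounded and we set $\Lambda_Z=1$.

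Throughout, $k_0K_{X_0}$ is very ample and $k=mk_0$ with $m\ge n+3$. By boundedness, one such $k$ serves all stable varieties of given dimension and volume. Let $N_k=h^0(X_0,kK_{X_0})$.

\begin{theorem}\label{thm-main}
Let $b_u\to o$ be any sequence with smooth fibres. After passing to a subsequence, there are bases $\{\sigma_{Z,i}\}_i$ of the spaces $H_Z$ and orthonormal bases $\{s^u_{Z,i}\}_{Z,i}$ of $\hcal_{b_u,k}$ with the following properties. Denote the induced embeddings by
\[
\Phi_u:X_{b_u}\to\PP^{N_k-1},\qquad \Phi_Z:Z^\circ\to\PP^{N_k-1},
\]
where $\Phi_Z$ uses only the coordinates labelled by $Z$.
\begin{itemize}
\item[(a)] We have
\[
\big\|s^u_{Z,i}-\Lambda_Z(b_u)^{-1/2}\sigma^u_{Z,i}\big\|\longrightarrow0,
\]
where the sections $\sigma^u_{Z,i}$ converge to an extension of $\sigma_{Z,i}$ to $X_0$ that vanishes on every stratum not containing $Z$. As $Z$ runs over the components of $X_0$, the $\sigma_{Z,i}$ form an orthonormal basis of $\hcal_{0,k}$. The corresponding $\Phi_Z$ thus form a Bergman embedding $\Phi_0$ of the klt locus of $X_0$.
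\item[(b)] The images $\Phi_u(X_{b_u})$ converge in the Hilbert scheme to a scheme $Y$ with support $\bigcup_{x\in X_0}Y_x$. Here $Y_x$ is the set of limit points of $\Phi_u(x_u)$ with $x_u\to x$. If $x$ is klt, then $Y_x=\{\Phi_0(x)\}$. For every stratum $Z$ and every $x\in Z^\circ$, the set $Y_x$ is projective, is rationally chain connected, and contains $\Phi_Z(x)$. Every component of $Y$ outside the closure of the image of $\Phi_0$ is uniruled.
\item[(c)] Suppose that the sequence is \emph{tame}, meaning that $\dist(b_u,o)\Lambda_Z(b_u)^p\to0$ for all $Z$ and all $p$. Embed $X_0$ by the extensions in \emph{(a)}. Then
\[
Y=\lim_{u\to\infty}\operatorname{diag}\big(\Lambda_Z(b_u)^{-1/2}\big)\cdot X_0 .
\]
For given $X_0$ and $k$, tame sequences have only finitely many limits up to projective equivalence.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item The $\sigma^u_{Z,i}$ are restrictions of fixed algebraic sections, defined after a base change. So (a) reduces the computation of $Y$ to algebra.
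\item Bubbles occur if and only if $X_0$ is not klt.
\item Sequences in a one-parameter family are tame. If moreover $X_0$ has simple normal crossings, (c) gives the bundles of Theorem~\ref{thm-sun}, with no assumption on the total space. See Section~\ref{subsec-snc}.
\item For $Z$ of positive codimension we do not compute the inner product on $H_Z$ for which $\{\sigma_{Z,i}\}$ is orthonormal. It affects $Y$ only through a block diagonal linear transformation.
\end{itemize}
\end{remark}

One would like $Y$ to depend only on $X_0$, or at least the finiteness in (c) to hold for all sequences. Both statements are false.

\begin{theorem}\label{thm-example}
Let $n\ge2$ and $d,k\ge n+3$, and let $X_0\subset\PP^{n+1}$ be a union of $d$ hyperplanes in general position. There are two sequences of smooth hypersurfaces converging to $X_0$ whose Bergman images have non-isomorphic limits. If $n\ge3$, uncountably many pairwise non-isomorphic limits occur.
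\end{theorem}

In particular, the Bergman image, taken modulo unitary transformations, does not extend continuously to the moduli space of stable varieties in any dimension $n\ge2$. The subsequence in Theorem~\ref{thm-main} cannot be avoided.

The construction also controls the Bergman kernel function $\rho_{b,k}$ of $\hcal_{b,k}$. We write $\asymp$ for equality up to a factor bounded above and below by positive constants.

\begin{theorem}\label{thm-kernel}
Uniformly over the smooth fibres with $b$ near $o$,
\[
\rho_{b,k}\le C\tau^c,\qquad \max_{X_b}\rho_{b,k}\asymp\max_{X_b}\tau^c .
\]
In the setting of Theorem~\ref{thm-sun}, let $y=|\log|t||$ and let $\kappa$ be the largest number of components of $X_0$ through a point. Then
\[
\min_{X_t}\rho_{t,k}\asymp\big(y^{1-2k}(\log y)^{2k}\big)^{\kappa-1}.
\]
\end{theorem}

In that setting $\max\tau^c\asymp y^{\kappa-1}$. There the estimate for the maximum and the upper bound for the minimum are due to Sun \cite{Sun3}.

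\medskip

We now comment on the proofs. The plan of extending sections from the strata, normalizing them and showing that they are almost orthonormal is Sun's. For a general sequence no model metric is available, and we use instead the estimate
\[
\omega_b^n\asymp\frac{\mu_b}{\tau^c\,\tau^l},
\]
where $\mu_b$ is the volume form of a fixed smooth metric on $K_{\xcal/B}$ (Theorem~\ref{thm-volume}). Earlier bounds for K\"ahler--Einstein potentials in stable families are due to Di Nezza--Guedj--Guenancia \cite{DGG} and, over higher-dimensional bases, to Song--Sturm--Wang \cite{SSW}. Their upper and lower bounds differ by unbounded functions. On a single stable variety, Tang \cite{Tang} refined the lower bound, and proved upper bounds when a suitable log crepant resolution exists.

Our lower bound combines Ko\l odziej's estimate with Y.~Li's idea \cite{Li} of proving Skoda inequalities on logarithmic cells. Our upper bound rests on a Harnack inequality that passes through the scales one at a time. It is an analytic relative of Izumi's inequality \cite{Izu}, and it uses Koll\'ar's theory of sources of log canonical centres \cite{KolS}. The resulting formula for the weights resembles the norm estimates for degenerating Hodge structures in several variables \cite{CKS}.

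\medskip

Section~\ref{sec-2} contains the reductions and some lemmas. Section~\ref{sec-3} constructs the sections and derives Theorem~\ref{thm-main} from three intermediate theorems. These are proved in Sections~\ref{sec-4}, \ref{sec-5} and \ref{sec-6}. Section~\ref{sec-6} ends with the proofs of Theorems~\ref{thm-example} and~\ref{thm-kernel}.

\section{Setting-up}\label{sec-2}

The letters $C$ and $\delta$ denote large and small positive constants, independent of the fibre, which may change from line to line. We write $\DD$ for the unit disc, $|S|$ for Lebesgue measure, and $dd^c=\sqrt{-1}\partial\bar\partial$.

We use the following forms of the \L ojasiewicz inequalities on compact sets \cite{BM}. For analytic sets $S,S'$ and a holomorphic map $g$,
\begin{equation}\label{e-loj}
\min(\tau_S,\tau_{S'})\asymp\tau_{S\cap S'},\qquad \tau_S\circ g\asymp\tau_{g^{-1}(S)} .
\end{equation}
Also, two points of a connected projective variety at distance $\varrho$ are joined in it by a path of length at most $C\varrho^\delta$. By \eqref{e-loj}, a base change alters $\tau^c$, $\tau^l$ and $\Lambda_Z$ only by bounded factors.

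\subsection{Prepared families}
Call a stable family \emph{prepared} if $B$ is smooth, of dimension $r$, and we are given the following.
\begin{itemize}
\item A simple normal crossing divisor $\Delta=\sum\Delta_\alpha$ on $B$, outside which the fibres are smooth. Put $D=\pi^*\Delta$.
\item A projective birational morphism $f:\wcal\to\xcal$, which is an isomorphism outside $D$, with $\wcal$ smooth and $f^*D$ a reduced simple normal crossing divisor.
\end{itemize}
We require that, in suitable local coordinates adapted to $\Delta$ and $f^*D$, the map $\wcal\to B$ is
\begin{equation}\label{e-semistable}
t_\alpha=\prod_{i\in I_\alpha}z_i\qquad(1\le\alpha\le r),
\end{equation}
with disjoint nonempty sets $I_\alpha$. Its fibres are denoted by $W_b$.

After an alteration of $B$, any stable family extends over a projective base, by the finite cover of the moduli space mentioned above. After a further alteration it is prepared. This last statement is the semistable reduction theorem of Adiprasito--Liu--Temkin \cite{ALT}, which builds on \cite{AK,ATW}.

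Given a sequence $b_u\to o$, pass to a subsequence whose Zariski closure is minimal, and replace $B$ by this closure. Every proper subvariety then contains only finitely many $b_u$. Lift the sequence to the alteration and pass to a convergent subsequence. In this way \emph{we may assume that the family is prepared, and that the sequence avoids any given divisor}. An estimate that holds along a subsequence of every sequence is uniform, so this reduction applies to uniform estimates too.

We say that $\Delta$ is \emph{complete at $b$} if $r$ of its components pass through $b$. Near any given $b$ this can be arranged by adding general divisors, and the family remains prepared.

\subsection{Centres}
Let the family be prepared. The pair $(\xcal,D)$ is log canonical \cite[Chapter 4]{KolF}. So $K_\wcal=f^*K_\xcal+\sum a_iE_i$ with $a_i\ge0$, where the $E_i$ are the components of $f^*D$. We call $E_i$ \emph{crepant} if $a_i=0$. The crepant strata of $\wcal$ are $\wcal$ itself and the components of intersections of crepant divisors. Their images are the log canonical centres of $(\xcal,D)$, including $\xcal$, and we call them \emph{centres}. A \emph{source} of a centre $Z$ is a crepant stratum that is minimal among those with image $Z$. We need three facts.

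\begin{itemize}
\item[(F1)] An intersection of centres is a union of centres. A union $S$ of centres is seminormal. If $M$ is Cartier and $M-K_\xcal-D$ is $\pi$-ample, then $R^i\pi_*(\ical_S\otimes M)=0$ for $i>0$.
\item[(F2)] All sources of $Z$ are birational over $Z$, and their birational class does not depend on the resolution. Let $\ell(Z)$ be their codimension in $\wcal$.
\item[(F3)] Let $F$ be a crepant stratum, with Stein factorization $F\to\tilde Z\to\xcal$, and let $Z'$ be a centre. Every irreducible component of the preimage of $Z'$ in $\tilde Z$ is the image of a crepant stratum contained in $F$.
\end{itemize}

Fact (F1) holds for every log canonical pair; see \cite{Amb1,Amb2} and \cite[Chapter 6]{Fuj}. Facts (F2) and (F3) are proved in \cite[Theorem 1 and Section 2]{KolS} for dlt models. They transfer to $\wcal$ as follows. A minimal model program for $(\wcal,f^*D)$ over $\xcal$ contracts $\sum a_iE_i$ and ends with a dlt model \cite[Section 3]{Bir}. It is an isomorphism off the support of $\sum a_iE_i$, and it strictly increases discrepancies wherever it is not an isomorphism. So it identifies the crepant strata of $\wcal$ with those of the dlt model, birationally and preserving inclusions.

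By (F3), if $Z'\subset Z$ are centres, then every source of $Z$ contains a source of $Z'$. For a centre $Z$ put
\[
A(Z)=\{\alpha:\pi(Z)\subset\Delta_\alpha\},\quad c(Z)=\codim_\xcal Z-\#A(Z),\quad l(Z)=\ell(Z)-\#A(Z).
\]

\begin{lemma}\label{lem-centres}
\begin{itemize}
\item[(i)] If $Z'\subset Z$, then $c(Z')\ge c(Z)$ and $l(Z')\ge l(Z)$.
\item[(ii)] If $\Delta$ is complete at $b$, the centres contained in $X_b$ are the strata of $X_b$.
\item[(iii)] For $x\in\xcal$ we have $c(x)=\max_{Z\ni x}c(Z)$ and $l(x)=\max_{Z\ni x}l(Z)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Choose sources $F'\subset F$. In a chart \eqref{e-semistable} they are cut out by sets of coordinates $J'\supset J$. Since $l(Z)=\sum_\alpha(\#(J\cap I_\alpha)-1)_+$, the second inequality follows. For each $\alpha\in A(Z')\setminus A(Z)$ in turn, add to $J$ one element of $J'\cap I_\alpha$. This gives a chain of centres between $Z$ and $Z'$ whose images in $B$ strictly decrease. The first inequality follows.

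(ii) A component $X'$ of $X_b$ is a centre, and $(\xcal,D)$ has simple normal crossings at its generic point. By (F2), a source $W'$ of $X'$ maps birationally onto it. By adjunction, the $W'$ form a resolution of $X_b$ as in the introduction, whose crepant strata are those of $\wcal$ contained in some $W'$. Every centre contained in $X'$ has a source in $W'$. This proves (ii), and also (iii) when $\Delta$ is complete at $b=\pi(x)$.

(iii) Let $B'$ be the smallest stratum of $(B,\Delta)$ through $b$. By (i) and (F1), both maxima are attained at a centre dominating $B'$. After we complete $\Delta$ at $b$, the crepant strata over $b$ are the components $F'$ of the sets $F\cap W_b$, where $F$ is an original crepant stratum with image $B'$. The map $F\to B'$ is smooth and projective near $b$. Hence $\dim f(F')$, which is the numerical dimension of $f^*K_{\xcal/B}$ on $F'$, equals $\dim f(F)-\dim B'$. So completing $\Delta$ changes neither maximum.
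\end{proof}

In a prepared family, $\{c\ge j\}$ and $\{l\ge j\}$ are therefore unions of centres. Alterations are proper and surjective, so these sets are closed in every stable family.

\subsection{Scales}
Let $x\in\xcal\setminus D$ and $y_\alpha=\tau_{\Delta_\alpha}(\pi(x))$. Locally we may use $y_\alpha=-\log|t_\alpha|$ instead. We measure subsets of $[1,\infty)$ by $dT/T$.

\begin{lemma}\label{lem-scales}
For all $T\ge1$ outside a set of measure at most $C$, the centres $Z$ with $\tau_Z(x)\ge T$ have a smallest member $Z(x,T)$, and $A(Z(x,T))=\{\alpha:y_\alpha\ge T\}$. If $S$ is a union of centres other than $\xcal$, then $\log\tau_S(x)$ is, up to $O(1)$, the measure of $\{T:Z(x,T)\subset S\}$. In particular
\begin{equation}\label{e-integral}
\log\tau^c(x)=\int_1^\infty c(Z(x,T))\frac{dT}T+O(1),
\end{equation}
and likewise with $l$ in place of $c$.
\end{lemma}

\begin{proof}
Let $T>C_0$, with $C_0$ large. By \eqref{e-loj} and (F1), the intersection of the centres with $\tau_Z(x)\ge T$ contains a centre $Z'$ with $\tau_{Z'}(x)\ge T/C_0$. This is the smallest member, unless one of the finitely many numbers $\tau_Z(x)$ lies in $[T/C_0,T)$. The components of $\pi^*\Delta_\alpha$ are centres, and $\tau_{\pi^*\Delta_\alpha}\asymp y_\alpha$. This gives the statement on $A$. The rest follows from the definitions and Lemma~\ref{lem-centres}.
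\end{proof}

\subsection{Two lemmas on small sets}

\begin{lemma}\label{lem-small}
Let $G:3\DD^p\to\DD^q$ be holomorphic, with $\sup_{\DD^p}|dG_1\wedge\dots\wedge dG_q|\ge e^{-T}$ for some $T\ge1$. If $S\subset\DD^q$ is a Borel set with $|S|\le e^{-\lambda T}$, then $|\DD^p\cap G^{-1}(S)|\le Ce^{-\delta\lambda}$. The constants depend only on $p$.
\end{lemma}

\begin{proof}
Complete $G$ by $p-q$ coordinates to a map $\hat G$ whose Jacobian $J$ satisfies $\sup_{\DD^p}|J|\ge\delta e^{-T}$. The functions $T^{-1}\log|J|$ lie in a compact family of plurisubharmonic functions on $2\DD^p$. By uniform exponential integrability \cite{GZ}, $|\DD^p\cap\{|J|<\eta\}|\le C\eta^{\delta/T}$ for $0<\eta\le 1$.

If $|J(z)|\ge\eta$, then $\hat G$ is injective on the ball of radius $\delta\eta$ about $z$. So $\hat G$ is at most $C\eta^{-2p}$-to-one on $\DD^p\cap\{|J|\ge\eta\}$. The part of $G^{-1}(S)$ in this set thus has measure at most $C\eta^{-2p-2}|S|$. Take $\eta=e^{-\lambda T/(2p+3)}$.
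\end{proof}

\begin{lemma}\label{lem-disc}
Let $v<0$ be subharmonic on $\DD$, let $0<\varrho\le1/4$, and let $\sup_{|w|\le\varrho}v=-M$. Then $|\{|w|\le\varrho:v(w)<-\lambda M\}|\le C\varrho^{\delta\lambda}$ for all $\lambda\ge0$.
\end{lemma}

\begin{proof}
Write $-v$ as the sum of a nonnegative harmonic function and the Green potential of a measure. By Harnack's inequality, the harmonic function and the part of the measure in $\{|\zeta|\ge\sqrt\varrho\}$ contribute at most $CM$ on $\{|w|\le\varrho\}$. Let $G$ be the potential of the remaining part, and $M_0$ its mass. Evaluating at a point where $v=-M$ gives $M_0\le CM/\log(1/\varrho)$. Jensen's inequality gives $\int_\DD e^{G/M_0}\le C$. Chebyshev's inequality now proves the claim for large $\lambda$. For bounded $\lambda$ it is trivial.
\end{proof}

\section{Outline of the proof of Theorem~\ref{thm-main}}\label{sec-3}

Fix a smooth Hermitian metric $h$ on the $\mathbb Q$-line bundle $K_{\xcal/B}$. On the regular part of $X_b$ it is the inverse of a volume form $\mu_b$. On smooth fibres define $\varphi$ by $\omega_b^n=e^\varphi\mu_b$. Then $\omega_b=\chi+dd^c\varphi$, where $\chi$ is the curvature form of $h$, and
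\begin{equation}\label{e-norm}
\|s\|^2=\int_{X_b}|s|_h^2\,e^{-(k-1)\varphi}\mu_b .
\end{equation}
Changing $h$ changes $\varphi$ by a locally bounded function. Locally over $B$ we may thus assume that $\chi$ is a multiple of a Fubini--Study form.

\begin{theorem}\label{thm-volume}
Over any compact subset of $B$ we have $e^{-\varphi}\asymp\tau^c\tau^l$, uniformly on all smooth fibres.
\end{theorem}

We next construct the sections. Assume that the family is prepared and that $\Delta$ is complete at $o$. Shrink $B$ to an affine neighbourhood of $o$, over which $L=kK_{\xcal/B}$ is a relatively very ample line bundle and every centre meets $X_0$.

For a stratum $Z$ of $X_0$, let $Z^*$ be the union of the centres that do not contain $Z$. By (F1) and Lemma~\ref{lem-centres}, $Z^*\cap X_0$ is the union of the strata not containing $Z$, and $Z\cap Z^*=\partial Z$. The sets $Z^\circ$ partition $X_0$. By seminormality, a section $\sigma\in H_Z$ extends by zero to $Z\cup Z^*$. By the vanishing theorem in (F1), it extends further to
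\[
\tilde\sigma\in H^0(\xcal,\ical_{Z^*}\otimes L).
\]
We call $\tilde\sigma$ an \emph{adapted extension}, and we choose it linearly in $\sigma$.

The resulting map $\bigoplus_ZH_Z\to H^0(X_0,L)$ is bijective. Indeed, order the strata by increasing dimension. The extensions from $H_Z$ vanish on all earlier strata, and any section vanishing on all earlier strata restricts to an element of $H_Z$. So adapted extensions of bases of the $H_Z$ form a frame of $\pi_*L$ near $o$.

By (F1), $H^i(Z,\ical_{\partial Z}\otimes jk_0K_{X_0})=0$ for $i>0$ and $j\ge2$. By Castelnuovo--Mumford regularity this sheaf is globally generated for $j\ge n+2$. Since $m\ge n+3$, the space $H_Z$ generates $\ical_{\partial Z}\otimes L$ and embeds $Z^\circ$.

\begin{remark}\label{rem-test}
Every point of $Z^*$ lies on a stratum of its own fibre that is contained in $Z^*$. To see this, complete $\Delta$ at its base point and use (F1). For fibres near $X_0$, this stratum misses $U_Z$. So an extension is adapted if it vanishes on all strata of nearby fibres that miss $U_Z$. This condition can be checked before the family is prepared.
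\end{remark}

For a tame sequence we use simpler extensions. Fix once and for all linear extension maps $H_Z\to H^0(X_0,L)$ whose images vanish on the strata not containing $Z$. Extend further, in any linear way, over a neighbourhood of $o$ in the \emph{original} base. We call the results \emph{plain extensions}.

\begin{theorem}\label{thm-orthon}
Choose bases $\{\sigma_{Z,i}\}$ of the $H_Z$. Let $\tilde\sigma_{Z,i}$ be adapted extensions, or plain extensions if the sequence is tame. Along a subsequence, the Gram matrices of the sections
\begin{equation}\label{e-frame}
\Lambda_Z(b_u)^{-1/2}\,\tilde\sigma_{Z,i}|_{X_{b_u}}
\end{equation}
converge to a positive definite block diagonal matrix, with one block for each $Z$. The sum of the $H_Z$ over the components of $X_0$ is $\hcal_{0,k}$, and the corresponding blocks are given by its inner product.
\end{theorem}

Change the bases of the $H_Z$ so that the limit is the identity matrix. Let $\Phi'_u$ be the embedding defined by \eqref{e-frame}.

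\begin{theorem}\label{thm-almost}
Along a further subsequence, the embeddings $\Phi_u'$ have properties \emph{(b)} and \emph{(c)} of Theorem~\ref{thm-main}.
\end{theorem}

Apply the Gram--Schmidt process to \eqref{e-frame}. The transition matrices tend to the identity. So the resulting orthonormal bases satisfy (a), and $\Phi_u$ has the same limits as $\Phi'_u$. This proves Theorem~\ref{thm-main}.

\section{Proof of Theorem~\ref{thm-volume}}\label{sec-4}

We may assume that the family is prepared. In Sections~\ref{subsec-cells} and \ref{subsec-lower} we work over a small neighbourhood of $o$, with $\Delta$ complete at $o$ and $b\notin\Delta$. Functions on $\xcal$ are also regarded as functions on $\wcal$.

\subsection{Cells}\label{subsec-cells}
Cover $W_o$ by finitely many small charts $U=\{|z_i|<\eta\}$ of the form \eqref{e-semistable}, each centred on $W_o$ and contained in a much larger chart. Fix $i_\alpha\in I_\alpha$. Let $\partial_1,\dots,\partial_n$ be the commuting vector fields
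\[
z_i\frac{\partial}{\partial z_i}-z_{i_\alpha}\frac{\partial}{\partial z_{i_\alpha}}\quad(i\in I_\alpha\setminus\{i_\alpha\}),\qquad
\eta\frac\partial{\partial z_i}\quad\Big(i\notin\bigcup I_\alpha\Big).
\]
They form a frame on $W_b\cap U$. Let $\nu_b$ be the dual volume form. The \emph{cell} centred at $q\in W_b\cap U$ is the image of $\DD^n$ under $\zeta\mapsto\exp(\sum\zeta_j\partial_j)q$. This map is defined on $3\DD^n$, and it identifies $\nu_b$ with Lebesgue measure.

For $i\in\bigcup I_\alpha$ put $\xi_i=-\log|z_i|$, and let $\xi'=1+\sum_{a_i>0}\xi_i$. Then
\begin{equation}\label{e-measure}
\mu_b\asymp\prod_i|z_i|^{2a_i}\,\nu_b\le Ce^{-\delta\xi'}\nu_b .
\end{equation}

\begin{lemma}\label{lem-count}
Let $p,T_1',\dots,T_n'\ge1$. Any subset of $W_b\cap U$ on which $\xi'\le p$ and $\tau^l_j\le T_j'$ for all $j$ is covered by at most $Cp^n\prod T'_j$ cells centred in that subset. Consequently
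\begin{equation}\label{e-mass}
\mu_b\{\tau^l_j\le T'_j\text{ for all }j\}\le C\prod_jT_j'.
\end{equation}
\end{lemma}

\begin{proof}
At a given point, select in each $I_\alpha$ an index with the largest $\xi_i$. The selected variables are determined by the others, of which there are at most $n$. An unselected variable is at most $p$ if its own divisor, or the selected divisor of its group, is not crepant.

List the remaining unselected variables as $\xi_{(1)}\ge\xi_{(2)}\ge\cdots$. The first $j$ of them, together with the selected variables of their groups, cut out a crepant stratum on whose image $l\ge j$. Hence $\xi_{(j)}\le C\tau^l_j\le CT'_j$. There are boundedly many selections and orderings, so the vector $(\xi_i)$ lies in a union of $Cp^n\prod T_j'$ unit cubes. This gives the first claim. Summing over integers $p$ with \eqref{e-measure} gives the second.
\end{proof}

For each chart choose sections $\varsigma_0,\dots,\varsigma_n$ of $k_0K_{\xcal/B}$ with two properties. First, $\varsigma_0$ does not vanish at the centre of the chart. Second, for $0\le j\le n$, the sections $\varsigma_0,\varsigma_{j+1},\dots,\varsigma_n$ have no common zero on $\{c\ge j\}$. General sections have the second property on $X_0$, where this set has dimension at most $n-j$, and hence near $X_0$. Put $g_i=\varsigma_i/\varsigma_0$. We make these choices before fixing the size of the chart, and rescale so that $|g_i|<1$ on the larger chart.

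The functions $g_{j+1},\dots,g_n$ are algebraically independent on every stratum of codimension $j$ of every nearby fibre, since they come from a finite map of the stratum to $\PP^{n-j}$.

\begin{lemma}\label{lem-jac}
On the cell centred at $q$, and for $1\le i\le n$,
\[
\sup|dg_i\wedge\dots\wedge dg_n|\ge\exp\big(-C(\tau^c_i(q)+\xi'(q))\big).
\]
\end{lemma}

\begin{proof}
Consider the maximal minors of the matrix $(\partial_jg_{i'})$, where $i'\ge i$, together with all their iterated derivatives along the $\partial_j$. Let $q'$ be a common zero that lies on no divisor with positive discrepancy. The orbit of $q'$ under the $\partial_j$ is an open piece of a fibre of a crepant stratum. By Lemma~\ref{lem-centres}(ii), its image is Zariski dense in a stratum of a fibre of $\pi$. The functions $g_i,\dots,g_n$ are dependent on this stratum, so its codimension is at least $i$.

Thus the common zeros lie in $\{c\ge i\}\cup\bigcup_{a_j>0}E_j$. Finitely many of the functions have the same common zeros in $\overline U$. By \eqref{e-loj}, one of them has modulus at least $\exp(-C(\tau^c_i+\xi'))$ at $q$. Cauchy's estimates on the cell finish the proof.
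\end{proof}

\subsection{The lower bound}\label{subsec-lower}
We use Ko\l odziej's estimate in the form of \cite[Theorem A]{DGG}. Let $\theta$ be a K\"ahler form on a compact $n$-fold. Let $\nu$ be a probability measure with $\int e^{-\delta(\phi-\sup\phi)}d\nu\le C$ for all $\theta$-psh $\phi$. Then the normalized solution of $(\theta+dd^c\phi)^n=(\int\theta^n)\,\nu$ is bounded in terms of $n$, $\delta$ and $C$ only.

\begin{proposition}\label{prop-sub}
Let $T_j,T_j'\ge1$, and let $\Omega\subset X_b$ be the set where $\tau^c_j\le T_j$ and $\tau_j^l\le T'_j$ for all $j$. There is a $\frac12\chi$-psh function $v$ on $X_b$ with $0\le v\le1$ and
\[
\big(\tfrac12\chi+dd^cv\big)^n\ge\frac{\delta\,\mu_b}{\prod_jT_jT_j'}\quad\text{on }\Omega .
\]
\end{proposition}

\begin{proof}
Fix a chart $U$ and an integer $p\ge1$ such that $\Omega_p=\Omega\cap U\cap\{\xi'\le p\}$ is nonempty. Cover $\Omega_p$ by cells as in Lemma~\ref{lem-count}. Average their normalized Lebesgue measures, and let $\nu$ be the push-forward of this average by $g=(g_1,\dots,g_n)$. On $(\PP^1)^n$ consider
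\[
\theta=\sum_i(pT_i)^{-1}dd^c\log(1+|w_i|^2).
\]

Let $\phi$ be $\theta$-psh with supremum $0$. Let $\phi_i(w_i,\dots,w_n)$ be its supremum over $w_1,\dots,w_{i-1}$, so that $\phi=\sum_i(\phi_i-\phi_{i+1})$. As a function of $w_i$, the function $pT_i(\phi_i-\phi_{i+1})$ is psh with respect to the Fubini--Study form and has supremum $0$. Exponential integrability on $\PP^1$ and Fubini's theorem give
\[
|\DD^{n-i+1}\cap\{\phi_i-\phi_{i+1}<-\lambda\}|\le Ce^{-\delta\lambda pT_i}.
\]
By Lemma~\ref{lem-jac}, we can apply Lemma~\ref{lem-small} on each cell to $(g_i,\dots,g_n)$, with $T=CpT_i$. We get $\nu\{\phi<-\lambda\}\le Ce^{-\delta\lambda}$.

So there is a solution of $(\theta+dd^c\phi)^n=(\int\theta^n)\nu$ with $-C\le\phi\le0$. The function
\[
\phi\circ g+\sum_i(pT_i)^{-1}\log\big(|\varsigma_0|_h^2+|\varsigma_i|_h^2\big)
\]
is $C\chi$-psh on $X_b$, is at most $C$, and is at least $-C$ on the cells. Truncate it from below and add a constant. This gives a $C\chi$-psh function $v_{U,p}$ with $0\le v_{U,p}\le C$, such that $C\chi+dd^cv_{U,p}\ge g^*(\theta+dd^c\phi)$ on the cells.

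The map $g$ is locally biholomorphic off a null set. Moreover $\int\theta^n\asymp p^{-n}\prod T_j^{-1}$, and there are at most $Cp^n\prod T_j'$ cells. Hence
\[
(C\chi+dd^cv_{U,p})^n\ge\frac{\delta\,p^{-2n}\,\nu_b}{\prod_jT_jT'_j}\quad\text{on }\Omega_p .
\]
Take $v=\delta\sum_{U,p}p^{-2}v_{U,p}$. Where $p-1<\xi'\le p$ we have $\mu_b\le Cp^{-4n}\nu_b$ by \eqref{e-measure}, and the claim follows.
\end{proof}

Replace the $2n$ functions $\tau^c_j,\tau^l_j$ by comparable functions of the form
\[
\tilde\tau_j=K-\log\sum|\varsigma|_h^2\qquad(1\le j\le2n).
\]
Here the $\varsigma$ generate the ideal of the corresponding set, twisted by a multiple of $K_{\xcal/B}$, and $K$ is a large constant. On $X_b$ we have $dd^c\tilde\tau_j\le C\chi$, with $C$ independent of $K$.

Put $\psi=-\sum\log\tilde\tau_j$, and let $\gamma$ be the minimum of $\varphi-\psi$ on $X_b$. Suppose it is attained at $x$, and set $S_j=\tilde\tau_j(x)$. The function
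\[
\beta=-\sum_j\Big(\log S_j+\frac{\tilde\tau_j}{S_j}-1\Big)
\]
is $\frac12\chi$-psh if $K$ is large. It satisfies $\beta\le\psi$, with equality at $x$. Where $\psi-\beta<2$, all the ratios $\tilde\tau_j/S_j$ lie in $[1/30,30]$.

Apply Proposition~\ref{prop-sub} with the $2n$ numbers $CS_j$, so that $\Omega$ contains the set where all $\tilde\tau_j\le30S_j$. Let $O=\{\varphi<\beta+v+\gamma+1\}$. This set contains a neighbourhood of $x$. On $O$ we have $\psi-\beta<2$. So $O\subset\Omega$, and $e^\varphi\le Ce^\gamma/\prod S_j$ on $O$. The comparison principle gives
\[
\frac{\delta\mu_b(O)}{\prod S_j}\le\int_O\big(\chi+dd^c(\beta+v)\big)^n\le\int_Oe^\varphi\mu_b\le\frac{Ce^\gamma\mu_b(O)}{\prod S_j}.
\]
Thus $\gamma\ge-C$, that is, $e^{-\varphi}\le C\tau^c\tau^l$.

\subsection{The upper bound}
We now work on the total space of a prepared family with projective base. Put $N=n+r$.

Holomorphic $n$-forms of an ambient space restrict to regular sections of $\omega_{\xcal/B}$. Hence $\chi^n\le C\mu_b$, and the maximum principle on the fibres gives $\varphi\le C$.

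\subsubsection*{Step 1: choice of points}
For $x,x'\in\xcal\setminus D$ put
\[
\mathsf d(x',x)=\max_Z\log^+\frac{\tau_Z(x)}{\tau_Z(x')},
\]
where $Z$ runs over the centres other than $\xcal$. This function satisfies the triangle inequality, and $\log(\tau^c\tau^l)(x')\ge\log(\tau^c\tau^l)(x)-2n\,\mathsf d(x',x)$.

Given $x'$, choose $x$ at which $\varphi-2n\,\mathsf d(\cdot,x')$ is within $1$ of its supremum and is at least $\varphi(x')$. Then $e^\varphi\tau^c\tau^l$ is at least as large at $x$ as at $x'$, and
\begin{equation}\label{e-pick}
\varphi\le\varphi(x)+1+2n\,\mathsf d(\cdot,x).
\end{equation}
So it suffices to bound $e^\varphi\tau^c\tau^l$ along a subsequence of any sequence of points $x$ satisfying \eqref{e-pick}. We suppress the index of the sequence. We may assume $x\to x_*$, and also $x_*\in D$, since otherwise there is nothing to prove.

Pass to a subsequence along which all the ratios $\tau_Z(x)/\tau_{Z'}(x)$ converge in $[0,\infty]$. The unbounded $\tau_Z(x)$, for $Z\ne\xcal$, then have orders of magnitude $T_1\gg\dots\gg T_q\gg1$. By \eqref{e-loj} and (F1), there is a smallest centre $Z_j$ with $\tau_{Z_j}(x)\gtrsim T_j$. Thus
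\[
\xcal=Z_0\supsetneq Z_1\supsetneq\dots\supsetneq Z_q\ni x_* .
\]
Put $d_j=\codim Z_j$ and $\ell_j=\ell(Z_j)$. Lemma~\ref{lem-scales} gives
\begin{equation}\label{e-product}
\Big(\tau^c\tau^l\prod_\alpha y_\alpha^2\Big)(x)\asymp\prod_{j=1}^qT_j^{(d_j-d_{j-1})+(\ell_j-\ell_{j-1})}.
\end{equation}

By prime avoidance there is a system of parameters $P=(P_1,\dots,P_N)$ of $\mathcal O_{\xcal,x_*}$ such that $P_1,\dots,P_{d_j}$ vanish on $Z_j$ for every $j$. After rescaling, $P:V\to\DD^N$ is a finite branched covering, of some degree $e$, from a small neighbourhood $V$ of $x_*$. The functions $P_{d_j+1},\dots,P_N$ are algebraically independent on $Z_j$. Let $\mu$ be the volume form on $V\setminus D$ given by a local generator of a multiple of $K_\xcal+D$.

\subsubsection*{Step 2: a Harnack inequality}

\begin{proposition}\label{prop-harnack}
Along a subsequence there are sets $R\subset P^{-1}(\frac12\DD^N)\setminus D$ such that
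\[
\mu(R)\asymp\prod_jT_j^{\ell_j-\ell_{j-1}},\qquad \tau_{Z_j}\ge\delta T_j\text{ on }R,
\]
and such that every continuous psh function $v<0$ on $V$ satisfies
\[
\frac1{\mu(R)}\int_R|v|\,d\mu\le C|v(x)|.
\]
\end{proposition}

\begin{proof}
\emph{A chain of sources.} We construct sources $F_0\supset\dots\supset F_q$ of $Z_0,\dots,Z_q$, and points $p_a\in F_a$ with $\dist(f(p_a),x)\le e^{-\delta T_a}$. Start with $F_0=\wcal$ and $p_0=f^{-1}(x)$, where $T_0=\infty$.

Given $F_a$ and $p_a$, let $F_a\to\tilde Z_a\to Z_a$ be the Stein factorization. By the \L ojasiewicz inequalities, a path in $\tilde Z_a$ of length at most $e^{-\delta T_{a+1}}$ joins the image of $p_a$ to some component $\tilde Z'$ of the preimage of $Z_{a+1}$. Along a subsequence, $\tilde Z'$ is fixed. By (F3), $\tilde Z'$ is the image of a crepant stratum $F'\subset F_a$. The centre $f(F')\subset Z_{a+1}$ is within $e^{-\delta T_{a+1}}$ of $x$, so it equals $Z_{a+1}$ by minimality.

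Choose a source $F_{a+1}\subset F'$ of $Z_{a+1}$. It maps onto $\tilde Z'$, so we can choose $p_{a+1}\in F_{a+1}$ over the end of the path. The preimage $\Gamma_a\subset F_a$ of the path is compact and connected, it contains $p_a$ and $p_{a+1}$, and $f(\Gamma_a)$ lies within $e^{-\delta T_{a+1}}$ of $x$.

\smallskip
\emph{Neighbourhoods.} Let $T_{q+1}$ be a large constant. For $p\in F_a$ put
\begin{gather*}
Q_a(p)=\{z\in\wcal:\dist(z,F_j)\le e^{-T_j}\text{ for }1\le j\le a,\ \dist(z,p)\le e^{-T_{a+1}}\},\\
M_a(p)=\inf_{Q_a(p)}|v| .
\end{gather*}
In coordinates adapted to the $F_j$, the set $Q_a(p)$ lies between two fixed dilates of a polydisc centred at $p$. The sub-mean value inequality on larger dilates has two consequences:
\begin{itemize}
\item[(1)] the Lebesgue mean of $|v|$ on $Q_a(p)$, or on any fixed dilate of this polydisc, is at most $CM_a(p)$;
\item[(2)] $M_a(p)\asymp M_a(p')$ if $p,p'\in F_a$ are at distance at most $e^{-T_{a+1}}$.
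\end{itemize}
Clearly $M_0(p_0)\le|v(x)|$. Since $Q_a(p_{a+1})\subset Q_{a+1}(p_{a+1})$, we also have $M_{a+1}(p_{a+1})\le M_a(p_{a+1})$. The main point is that, for $a<q$,
\begin{equation}\label{e-step}
M_a(p_{a+1})\le CM_a(p_a).
\end{equation}
Iterating (2) does not prove this, since the number of steps is unbounded. We show instead that $M_a$ takes at most $e$ orders of magnitude on $\Gamma_a$.

\smallskip
\emph{Proof of \eqref{e-step}.} Put $\theta_i=T_j$ if $d_{j-1}<i\le d_j$ with $j\le a$, and $\theta_i=T_{a+1}$ if $i>d_a$. For small $\delta$, the polydisc
\[
\Pi=\{w:|w_i-P_i(x)|\le e^{-\delta\theta_i}\}
\]
contains $P\circ f(Q_a(p))$ for all $p\in\Gamma_a$.

Let $v_1(w)\ge\dots\ge v_e(w)$ be the values of $v$ on $P^{-1}(w)$, with multiplicity, and let $S_\beta=v_1+\dots+v_\beta$. The function $S_\beta$ is continuous, and off the branch locus it is a maximum of psh functions. So it is psh on $\DD^N$. Also $|S_\beta|\asymp|v_\beta|$. Put $K_\beta=\inf_\Pi|S_\beta|$.

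Let $S_{\beta,i}(w_i,\dots,w_N)$ be the supremum of $S_\beta$ over the first $i-1$ factors of $\Pi$. Thus $S_{\beta,1}=S_\beta$ and $S_{\beta,N+1}=-K_\beta$. Apply Lemma~\ref{lem-disc} in the variable $w_i$, on the disc of radius $1/2$ about $P_i(x)$. Inside the product of the last $N-i+1$ factors of $\Pi$, we get
\begin{equation}\label{e-bad}
|\{S_{\beta,i}<\lambda S_{\beta,i+1}\}|\le Ce^{-\delta\lambda\theta_i}.
\end{equation}

Let $p\in\Gamma_a$ and $\theta_i=T_j$. The form $dP_i\wedge\dots\wedge dP_N$ is not identically zero on $F_{j-1}$, and so its vanishing order there is bounded on compact sets. Its supremum on the ball in $F_{j-1}$ with centre $p$ and radius $\delta e^{-T_j}$ is therefore at least $e^{-CT_j}$. This ball lies in the polydisc inscribed in $Q_a(p)$. Rescale that polydisc to $\DD^N$. Its radii along $F_{j-1}$ are at least $\delta e^{-T_j}$, so Lemma~\ref{lem-small} applies to $(P_i,\dots,P_N)\circ f$ with $T=C\theta_i$.

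For a large constant $\lambda$, the preimages of all the sets \eqref{e-bad} thus fill at most a quarter of the inscribed polydisc. On the rest, $K_\beta\le|S_\beta\circ P|\le\lambda^NK_\beta$ for every $\beta$. So at each such point $|v|\asymp K_\beta$ for some $\beta$. By (1), $|v|\asymp M_a(p)$ on three quarters of the polydisc. Hence $M_a(p)\asymp K_\beta$ for some $\beta$.

So on $\Gamma_a$ the function $\log M_a$ takes values in $e$ intervals of bounded length. By (2) and the connectedness of $\Gamma_a$, its set of values has only bounded gaps. Its oscillation is therefore bounded, which proves \eqref{e-step}. We conclude that $M_q(p_q)\le C|v(x)|$.

\smallskip
\emph{The set $R$.} We may assume that $p_q$ converges. Near its limit choose coordinates in which $F_j=\{z_1=\dots=z_{\ell_j}=0\}$, where these $z_i$ define the crepant divisors containing $F_j$. Put $\xi^0_i=T_j$ for $\ell_{j-1}<i\le\ell_j$. Let $B'$ be a small fixed ball in the remaining coordinates, close to the limit and away from the other components of $f^*D$. Let $R$ be the image under $f$ of
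\[
\{\xi_i^0\le-\log|z_i|\le2\xi_i^0\text{ for }i\le\ell_q\}\times B' .
\]
On this set, $\mu$ is comparable to $\prod_{i\le\ell_q}|z_i|^{-2}$ times Lebesgue measure. This gives the first two properties of $R$.

Let $\bar v(\xi)$ be the mean of $|v|$ over $\{-\log|z_i|=\xi_i\}\times B'$. It is positive, concave, and nondecreasing in each variable. Monotonicity and (1) give $\bar v(\xi^0)\le CM_q(p_q)$. Concavity on the segment from $\xi^0/2$ to $2\xi^0$ gives $\bar v(2\xi^0)\le3\bar v(\xi^0)$. So $\bar v\le C|v(x)|$ for $\xi^0\le\xi\le2\xi^0$.
\end{proof}

\subsubsection*{Step 3: conclusion}
By Schumacher's theorem \cite{Sch}, the fibrewise K\"ahler--Einstein metrics of a smooth family induce a semipositively curved metric on the relative canonical bundle. That is, $\chi+dd^c\varphi\ge0$ on $\xcal\setminus D$. Let $\rho$ be a bounded potential of $\chi$ on $V$, and let $t$ be coordinates on $B$ at $\pi(x_*)$. Put
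\[
\Psi=\rho+\varphi-2\sum_\alpha\log y_\alpha+|t|^2,
\]
where $y_\alpha=-\log|t_\alpha|$ and $\alpha$ runs over the components of $\Delta$ through $\pi(x_*)$. Then $\Psi$ is psh on $V\setminus D$, it tends to $-\infty$ along $D$, and
\begin{equation}\label{e-subsol}
(dd^c\Psi)^N\ge\delta e^\Psi\mu .
\end{equation}

For each centre $Z\neq\xcal$ through $x_*$, let $|\ical_Z|\le e^{-1}$ be the norm of a system of generators of its ideal on $V$. The function
\[
\vartheta=\max_Z\frac{\log|\ical_Z|}{\tau_Z(x)}
\]
is negative and psh. Each such $Z$ contains some $Z_j$ with $T_j\asymp\tau_Z(x)$. So $\vartheta\le-\delta_0$ on $R$, for a constant $0<\delta_0<1$. By \eqref{e-pick},
\[
\Psi\le\Psi(x)+C+C\log^+(1/|\vartheta|).
\]

Let $\epsilon>0$ be small. Choose a constant $M$, depending only on $\epsilon$, such that $\Psi-\Psi(x)\le M\epsilon/2$ on $\{\vartheta<-\epsilon\}$. Define $v=\vartheta$ on $\{\vartheta\ge-\epsilon\}$, and
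\[
v=\max\Big\{\vartheta,\ -1,\ \frac{\Psi-\Psi(x)}M-2\epsilon\Big\}\quad\text{on }\{\vartheta<-\epsilon\}.
\]
The two definitions agree near $\{\vartheta=-\epsilon\}$. So $v$ is continuous and psh, $-1\le v<0$, and $|v(x)|\le2\epsilon$.

By Proposition~\ref{prop-harnack}, $v\ge-C_1\epsilon$ on a subset $R'\subset R$ with $\mu(R')\ge\mu(R)/2$. The constant $C_1$ does not depend on $\epsilon$, so we can fix $\epsilon$ with $C_1\epsilon<\delta_0$. Near $R'$ the function $v$ then equals the third entry of the maximum, and $\Psi\ge\Psi(x)-C$ on $R'$. By \eqref{e-subsol},
\[
\int_R(dd^cv)^N\ge\delta e^{\Psi(x)}\prod_jT_j^{\ell_j-\ell_{j-1}} .
\]

On the other hand, $P(R)$ lies in the polydisc $\Pi'$ centred at $0$ with radii $e^{-\delta T_j}$ for $d_{j-1}<i\le d_j$, and $1/2$ for $i>d_q$. The Bedford--Taylor capacity in $\DD^N$ of a concentric polydisc with radii $\varrho_i$ is a constant times $\prod_i|\log\varrho_i|^{-1}$. The sum $P_*v$ of $v$ over the fibres of $P$ is psh, with values in $[-e,0]$. Hence
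\[
\int_R(dd^cv)^N\le\int_{\Pi'}(dd^cP_*v)^N\le C\prod_jT_j^{-(d_j-d_{j-1})}.
\]
The last two displays and \eqref{e-product} give $(e^\varphi\tau^c\tau^l)(x)\le C$. This completes the proof of Theorem~\ref{thm-volume}.

\section{Proof of Theorem~\ref{thm-orthon}}\label{sec-5}

We return to the setting of Section~\ref{sec-3} and write $b$ for $b_u$. Passing to a subsequence, we may assume $y_1\ge\dots\ge y_r\to\infty$, where $y_\alpha=-\log|t_\alpha|$. Put
\[
\Theta=(\tau^c)^{k-1}(\tau^l)^k,\qquad \wt=(k-1)c+kl .
\]
By \eqref{e-norm} and Theorem~\ref{thm-volume}, the integrand of $\|s\|^2$ is comparable to $|s|_h^2\,\Theta\,\mu_b/\tau^l$.

\subsection{The weights}
Fix a stratum $Z$ of $X_0$. The centres $Z'$ with $A(Z')\subset\{1,\dots,\alpha\}$ are the centres of the pair $(\xcal,\pi^*(\Delta_1+\dots+\Delta_\alpha))$. By (F1) for this pair, there is a smallest one that contains $Z$. Call it $Z^\alpha$. Then $A(Z^\alpha)=\{1,\dots,\alpha\}$ and
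\[
\xcal=Z^0\supset Z^1\supset\dots\supset Z^r=Z .
\]
Put $Z(T)=Z^\alpha$ for $y_{\alpha+1}<T\le y_\alpha$, where $y_0=\infty$ and $y_{r+1}=1$. We will show that
\begin{equation}\label{e-monomial}
\Lambda_Z\asymp\Lambda_Z':=\exp\int_1^\infty\wt(Z(T))\frac{dT}T=\prod_{\alpha=1}^ry_\alpha^{\wt(Z^\alpha)-\wt(Z^{\alpha-1})}.
\end{equation}

For $x\in X_b$, let $m_Z(x)$ be the measure of $\{T:Z(x,T)\ne Z(T)\}$, where we discard the exceptional $T$ of Lemma~\ref{lem-scales}. If $T\le\tau_{Z^*}(x)$, then $Z(x,T)\subset Z^*$, so $Z(x,T)\ne Z(T)$. Hence
\begin{equation}\label{e-mz}
\tau_{Z^*}\le Ce^{m_Z}.
\end{equation}
If $T>\tau_{Z^*}(x)$, then $Z(x,T)$ contains $Z$, and it has the same set $A$ as $Z(T)$. So it contains $Z(T)$. If the inclusion is strict, then $Z(x,T)$ has smaller $c$ and no larger $l$, so its $\wt$ is smaller by at least one. By \eqref{e-integral},
\begin{equation}\label{e-pointwise}
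\Theta\le C\,\tau_{Z^*}^{\,C}\,e^{-m_Z}\Lambda'_Z .
\end{equation}
Since $\tau_{Z^*}$ is bounded on $X_b\cap U_Z$, we get $\Lambda_Z\le C\Lambda_Z'$.

For the converse, choose sources $F_1\supset\dots\supset F_r$ of $Z^1,\dots,Z^r$. Take a chart at a general point of $F_r$ lying over $U_Z$. All the divisors in this chart contain $F_r$ and are crepant. Let $J_\alpha\subset I_1\cup\dots\cup I_\alpha$ be the set of coordinates cutting out $F_\alpha$, and choose $i_\alpha\in J_\alpha\cap I_\alpha$. For a small constant $\epsilon$, define $R_Z\subset X_b$ by
\[
\epsilon y_\alpha\le\xi_i\le2\epsilon y_\alpha\qquad\big(i\in J_\alpha\setminus(J_{\alpha-1}\cup\{i_\alpha\})\big),
\]
with the coordinates along $F_r$ in a small fixed ball.

An index of $I_\alpha$ first appears in some $J_{\alpha'}$ with $\alpha'\ge\alpha$. So $\xi_{i_\alpha}\ge y_\alpha/2$ on $R_Z$, and therefore $\tau_{Z^\alpha}\ge\delta y_\alpha$ there. It follows that on $R_Z$
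\begin{equation}\label{e-region}
\tau^c\ge\delta\prod_\alpha y_\alpha^{c(Z^\alpha)-c(Z^{\alpha-1})},\qquad
\tau^l\ge\delta\prod_\alpha y_\alpha^{l(Z^\alpha)-l(Z^{\alpha-1})}\asymp\mu_b(R_Z).
\end{equation}
Thus $\Theta\ge\delta\Lambda'_Z$ on $R_Z$, which proves \eqref{e-monomial}. By \eqref{e-pointwise}, $m_Z$ is bounded on $R_Z$.

We record two consequences. For $T\le y_r$ we have $Z(T)=Z$. If $Z'\subset Z$, then $Z'(T)\subset Z(T)$ for all $T$. Hence
\begin{align}
m_Z+m_{Z'}&\ge\log y_r-C&&\text{if }Z\ne Z',\label{e-disjoint}\\
\Lambda_{Z'}/\Lambda_Z&\ge\delta y_r\to\infty&&\text{if }Z'\subsetneq Z.\label{e-order}
\end{align}

\subsection{The block structure}
Let $\sigma\in H_Z$ have adapted extension $\tilde\sigma$. Then $|\tilde\sigma|_h^2\le Ce^{-\delta\tau_{Z^*}}$, so \eqref{e-pointwise} gives
\begin{equation}\label{e-decay}
\Lambda_Z^{-1}|\tilde\sigma|_h^2\,\Theta\le Ce^{-m_Z}.
\end{equation}
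Let $p\ge1$. By Lemma~\ref{lem-scales}, on $\{m_Z\le p\}$ each $\log\tau^l_j$ stays in an interval of length $2p+C$. Cut these intervals into unit pieces and apply \eqref{e-mass}. We get $\int_{\{m_Z\le p\}}\mu_b/\tau^l\le Cp^n$. Therefore
\begin{equation}\label{e-tail}
\Lambda_Z^{-1}\int_{\{m_Z\ge p-1\}}|\tilde\sigma|_h^2e^{-(k-1)\varphi}\mu_b\le Ce^{-p/2}.
\end{equation}

Taking $p=1$ shows that the Gram matrices are bounded. By \eqref{e-disjoint}, \eqref{e-tail} and the Cauchy--Schwarz inequality, the entries belonging to two different strata tend to zero. If $\sigma\ne0$, the mean of $|\tilde\sigma|_h^2$ on $R_Z$ is bounded below, because $f^*\sigma$ is not identically zero on $F_r$. By \eqref{e-region}, $\|\tilde\sigma\|^2\ge\delta\Lambda_Z$. So every subsequential limit of the Gram matrices is block diagonal and positive definite.

Now let the sequence be tame and let $\tilde\sigma$ be a plain extension. Write $\varrho$ for $\dist(b_u,o)$ in the original base. By Remark~\ref{rem-test}, the pull-back of $\tilde\sigma$ vanishes, near $X_0$, at the points of $Z^*$ that lie over the original point $o$. So \eqref{e-loj} gives
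\[
|\tilde\sigma|_h^2\le C\big(e^{-\delta\tau_{Z^*}}+\varrho^\delta\big).
\]
The complements of the sets $Z^*$ cover $X_0$. The estimates above therefore bound both $\sup\Theta$ and $\int\Theta\mu_b/\tau^l$ by $C\max_Z\Lambda_Z$. By tameness, \eqref{e-decay} and \eqref{e-tail} still hold up to an additive $o(1)$, and the conclusions are the same.

\subsection{The blocks of the components}
By Theorem~\ref{thm-volume}, $\varphi$ is uniformly bounded near compact subsets of the klt locus of $X_0$. Near $X_0^\reg$ the family is locally a product. So along a subsequence, $\varphi|_{X_b}$ converges in $L^1_{\mathrm{loc}}$ to a locally bounded $\chi$-psh function $\varphi_0\le C$ on $X_0^\reg$.

We check that no mass is lost at the singular points. First, $\tau^l_j\le\tau^c_1$ for all $j$. So Theorem~\ref{thm-volume} and \eqref{e-mass} give
\[
\int_{\{\tau_1^c\ge T\}}\omega_b^n\le C\,\frac{(1+\log T)^n}T .
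\]
Second, consider a chart centred over a klt point. By Lemma~\ref{lem-count} and \eqref{e-measure}, $\mu_b\{\xi'>p\}\le Ce^{-\delta p}$ in this chart. Each $I_\alpha$ contains at most one crepant index. So on $\{\xi'\le p\}$ the map $\wcal\to B$ is a submersion, and $\mu_b$ has bounded density. There $W_o$ consists of crepant strata that dominate components of $X_0$, and the preimage of $\mathrm{Sing}(X_0)$ is a null set. Thus small neighbourhoods of compact sets of singular klt points have uniformly small $\mu_b$-mass.

It follows that $\int e^{\varphi_0}\mu_o=\int_{X_0}\chi^n$. Subsolutions of the Monge--Amp\`ere equation are preserved under these limits, by the concavity of $\det^{1/n}$ \cite{GZ}. So $(\chi+dd^c\varphi_0)^n\ge e^{\varphi_0}\mu_o$. The left side has mass at most $\int_{X_0}\chi^n$. Hence equality holds and $\varphi_0$ has full mass. By uniqueness \cite{BG}, $\varphi_0$ is the K\"ahler--Einstein potential of $X_0$.

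Let $Z$ be a component of $X_0$ and $\sigma\in H_Z$. By \eqref{e-mz}, the sets $\{m_Z\le p\}$ accumulate only on a compact subset of $Z^\circ$. Together with \eqref{e-tail} and the preceding paragraphs, this gives
\[
\|\tilde\sigma\|^2\longrightarrow\int_Z|\sigma|_h^2e^{-(k-1)\varphi_0}\mu_o .
\]
In particular $H_Z\subset\hcal_{0,k}$.

Conversely, let $s\in\hcal_{0,k}$. Since $\varphi_0\le C$, we have $\int|s|_h^2\mu_o<\infty$. So $s$ extends to the normalization of $X_0$, and its pull-back to a resolution vanishes on every divisor of coefficient one. By (F3), it vanishes on the whole preimage of $\{c\ge1\}$. Outside this set $X_0$ is normal. By seminormality $s$ descends to $X_0$, and it lies in the sum of the $H_Z$ over the components. This completes the proof of Theorem~\ref{thm-orthon}.

\section{Almost Bergman embeddings}\label{sec-6}

\subsection{Proof of Theorem~\ref{thm-almost}}
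Pass to a subsequence along which both the images and the graphs of $\Phi'_u$ converge in their Hilbert schemes. Call the limits $Y$ and $\hat Y\subset X_0\times\PP^{N_k-1}$. The supports converge in the Hausdorff sense. So $Y_x$ is the fibre of $\hat Y$ over $x$, and $\hat Y$ maps onto the support of $Y$.

By \eqref{e-order}, $\Lambda_Z\to\infty$ unless $Z$ is a component. So $\Phi'_u$ converges to $\Phi_0$ near every klt point.

For any stratum $Z$, take points of $R_Z$ whose coordinates along $F_r$ are fixed. They converge to a point $x\in Z^\circ$. Along them $\Theta\asymp\Lambda_Z$ and $m_Z$ is bounded. By \eqref{e-disjoint} and \eqref{e-decay}, the blocks other than that of $Z$ are negligible, so $\Phi_Z(x)\in Y_x$. Such points $x$ are Zariski dense in $Z$. Since $\hat Y$ is Zariski closed, the same holds for all $x\in Z^\circ$.

In the relative Hilbert scheme of $\xcal\times\PP^{N_k-1}$ over $B$, the subschemes that project isomorphically onto a smooth fibre form a Zariski open set. The point $\hat Y$ is in its closure. So $\hat Y$ is the special fibre of a flat family $\hat{\mathcal Y}$ over a smooth curve $B_1\to B$, all of whose other fibres are such graphs. The projection
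\[
\hat{\mathcal Y}\longrightarrow\xcal_1=\xcal\times_BB_1
\]
is a projective birational morphism of varieties. The pair $(\xcal_1,X_0)$ is log canonical and $\xcal_1$ is smooth off $X_0$, so $\xcal_1$ is klt. By the theorem of Hacon--McKernan \cite{HM}, the fibres of a projective birational morphism onto a klt variety are rationally chain connected. So this holds for the $Y_x$.

A component of $\hat Y$ that does not lie over the non-klt locus is the closure of a component of the graph of $\Phi_0$. Any other component has positive-dimensional fibres over $X_0$. Its general point therefore lies on a rational curve in $\hat Y$, and that curve lies in the component. So the component is uniruled, and so is any $n$-dimensional image of it. This proves (b).

Suppose that the sequence is tame. The plain extensions define a morphism from a neighbourhood of $o$ in the original base to the Hilbert scheme. In Pl\"ucker coordinates it is given by a vector $\mathbf h(b)=\mathbf h(o)+O(\dist(b,o))$, with $\mathbf h(o)\neq0$. The matrix $\operatorname{diag}(\Lambda_Z^{-1/2})$ and its inverse act on these coordinates with norm at most a fixed power of $\max\Lambda_Z$. By tameness, the images of $\mathbf h(b_u)$ and of $\mathbf h(o)$ have the same limit in projective space. This is the formula in (c).

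A change of the bases $\{\sigma_{Z,i}\}$ is block diagonal, so it commutes with the torus $\prod_Z\C^*$. Up to projective equivalence, $Y$ therefore lies in the closure of a single torus orbit, which depends only on $X_0$ and $k$. This closure contains finitely many orbits. This proves (c), and completes the proofs of Theorems~\ref{thm-almost} and~\ref{thm-main}.

\subsection{One-parameter families with normal crossing limit}\label{subsec-snc}
Suppose that the $b_u$ lie on a holomorphic disc $t\mapsto b(t)$ whose fibres are smooth for $t\ne0$. This includes the setting of Theorem~\ref{thm-sun}, since such a family is pulled back from a Hilbert scheme. Over the disc, the sets $\{c\ge j\}$ and $\{l\ge j\}$ with $j\ge1$ lie in $X_0$. With $y=-\log|t|$, formula \eqref{e-weight} becomes $\Lambda_Z\asymp y^{\wt(Z)}$. So the sequence is tame.

Assume that $X_0$ has simple normal crossings. Let $x\in X_0$, and let $I$ be the set of components through $x$, so that locally $X_0=\{\prod_{i\in I}z_i=0\}$. For $\emptyset\ne J\subset I$, let $X_J$ be the corresponding stratum through $x$, and put $z_{I\setminus J}=\prod_{i\in I\setminus J}z_i$. We may take
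\[
\Lambda_{X_J}=y^{(2k-1)(\#J-1)} .
\]

Work on the component $X_j$, where $j\in I$. If $j\notin J$, the block of $X_J$ vanishes there. If $j\in J$, it equals $z_{I\setminus J}\,\mathbf v_J(z)$ for a holomorphic vector with $\mathbf v_J(x)\ne0$. The block of a stratum $Z\not\ni x$ lies in the ideal generated by the $z_{I\setminus J}$ with $X_J\supset Z$, so it is negligible by \eqref{e-order}.

Put $w_i=y^{k-1/2}z_i$. The limits in (c) that come from points of $X_j$ tending to $x$ form the Segre variety
\[
\Sigma_{x,j}=\Big\{\big[w_{I\setminus J}\,\mathbf v_J(x)\big]_{j\in J\subset I}:w\in(\PP^1)^{I\setminus\{j\}}\Big\}.
\]
Each $\mathbf v_J$ embeds $X_J$, because $\ical_{\partial X_J}\otimes L$ is very ample. As $x$ moves in $X_I^\circ$, the closure of the union of the $\Sigma_{x,j}$ is thus a $(\PP^1)^{\#I-1}$-bundle over $X_I$. The bundles for $j\ne j'$ meet in the $(\PP^1)^{\#I-2}$-bundle $\{w_{j'}=0\}$. The support of $Y$ is the union of all these bundles, as in Theorem~\ref{thm-sun}.

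\subsection{Proof of Theorem~\ref{thm-example}}
Let $X_0=\{x_1\cdots x_d=0\}$, where the $x_i$ are linear forms in general position. Its strata are the linear spaces $X_J=\{x_j=0,\ j\in J\}$, on whose general points $c=l=\#J-1$. Put $I=\{1,2,3\}$ and $Z=X_I\cong\PP^{n-2}$. We use homogeneous coordinates $(x_1,x_2,x_3,\zeta)$.

\subsubsection*{The family}
Give $x_1,x_2,x_3$ the weights $2,1,1$. Let $G$ be general among the forms of degree $d$ whose weighted order along $Z$ is at least $4$. Then
\[
G=a(\zeta)x_1^2+(\text{terms of ordinary order at least $3$ along }Z),
\]
where $a$ is a general form of degree $d-2$ on $Z$. For a general form $F$ of degree $d$, consider near $t=0$ the stable family
\[
X_t=\{x_1\cdots x_d+t_2G+t_1F=0\}.
\]

Non-klt hypersurfaces have codimension at least two among all hypersurfaces, since the general singular one has a single node. As $F$ is general, our plane meets this locus in only finitely many points off the line $\{t_1=0\}$. So $X_t$ is klt for small $t$ with $t_1\ne0$.

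For small $t_2\neq0$, the fibre $X_{(0,t_2)}$ is a general member of the linear system from which $G$ was chosen. The exceptional divisor $E$ of the weighted blow-up of $Z$ has log discrepancy $4$, and the system becomes free after $4E$ is subtracted. By Bertini's theorem, the strict transform together with its intersection with $E$ is a plt pair. It is crepant over $X_{(0,t_2)}$, and its boundary is irreducible and dominates $Z$. So $Z$ is the only proper stratum of $X_{(0,t_2)}$, with $c=2$ and $l=1$.

For $y_1\ge y_2$, formula \eqref{e-weight} therefore allows us to take
\[
\Lambda_{X_J}=
\begin{cases}
y_2^{(2k-1)(\#J-1)}\,(y_1/y_2)^{3k-2}&\text{if }J\supset I,\\[2pt]
y_2^{(2k-1)(\#J-1)}&\text{otherwise.}
\end{cases}
\]
Here $L=\mathcal O(k(d-n-2))$. The elements of $H_{X_J}$ are the restrictions of the forms $q\prod_{i\notin J}x_i$, where $q$ has degree $k(d-n-2)-d+\#J\ge1$. By Remark~\ref{rem-test}, these forms are adapted extensions. Let $\mathbf q_J$ be the vector of the forms $q$ that correspond to the chosen basis.

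\subsubsection*{The sequence}
Choose $t\to0$ with $X_t$ smooth and $y_1\asymp1/|t_2|$. Put
\[
\epsilon^2=\Lambda_{X_{\{1,2\}}}/\Lambda_Z\asymp y_2^{k-1}|t_2|^{3k-2}.
\]
Then $\epsilon/t_2\to0$ and $t_1/(t_2\epsilon^2)\to0$.

Substitute $x_i=\epsilon w_i$ for $i\in I$, with $w$ bounded and $\zeta$ in a compact subset of $Z^\circ$. Relative to the block of $Z$, the block of $X_J$ has size at most
\[
C(\Lambda_Z/\Lambda_{X_J})^{1/2}\epsilon^{\#(I\setminus J)} .
\]
This tends to zero unless $J\subset I$ and $\#J\ge2$. So the ambient maps defining $\Phi_u'$ converge to the embedding
\[
\Xi(\zeta,w)=\big[\mathbf q_I(\zeta):w_1\mathbf q_{\{2,3\}}(\zeta):w_2\mathbf q_{\{1,3\}}(\zeta):w_3\mathbf q_{\{1,2\}}(\zeta):0\big].
\]

The equation of $X_t$, divided by $t_2\epsilon^2$, converges to $a(\zeta)w_1^2=0$. By Hurwitz's theorem, $Y$ contains the image of this set under $\Xi$. Thus $Y$ has a component $Y'$ coming from $\{w_1=0\}$, which is a $\PP^2$-bundle over $Z$. If $n\ge3$, it also contains a $\PP^3$-bundle $Y''$ over $\{a=0\}\subset Z$. This has dimension $n$, so it is a union of components of $Y$.

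\subsubsection*{Case $n=2$}
Here $Y'\cong\PP^2$. With the images of the components of $X_0$, the limit has at least $d+1$ components isomorphic to $\PP^2$. By Section~\ref{subsec-snc}, the limit along a one-parameter smoothing has exactly $d$.

\subsubsection*{Case $n=3$}
Here $Y'$ is a $\PP^2$-bundle over $\PP^1$, and its bundle structure is unique. The components of $Y''$ meet $Y'$ in the fibres over the $d-2\ge4$ roots of $a$. A given scheme has finitely many components, so it yields only finitely many cross-ratios in this way. Varying $a$ gives uncountably many cross-ratios, and hence uncountably many limits.

\subsubsection*{Case $n\ge4$}
Here $\{a=0\}$ is a general hypersurface of degree $d-2\ge n+1$ in $\PP^{n-2}$, so it is a canonically polarized manifold. It is the base of the maximal rationally connected fibration of $Y''$, and so it is determined by $Y''$ up to isomorphism. Varying $a$ again gives uncountably many limits. \qed

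\subsection{Proof of Theorem~\ref{thm-kernel}}
It suffices to argue along a subsequence of any sequence $b_u\to o$. By Theorems~\ref{thm-volume} and~\ref{thm-orthon},
\begin{equation}\label{e-kernel}
\rho_{b,k}\asymp(\tau^c\tau^l)^k\sum_{Z,i}\frac{|\tilde\sigma_{Z,i}|_h^2}{\Lambda_Z}=\tau^c\sum_{Z,i}\frac{|\tilde\sigma_{Z,i}|_h^2\,\Theta}{\Lambda_Z}.
\end{equation}
By \eqref{e-decay}, $\rho_{b,k}\le C\tau^c$. On each $R_Z$ we have $\rho_{b,k}\ge\delta\tau^c$.

Every $x\in X_b$ satisfies $\tau_{Z^*}(x)\le C$ for some stratum $Z$. Then $Z(x,T)\supset Z(T)$ for all non-exceptional $T>C$. By \eqref{e-integral} and \eqref{e-region}, $\tau^c(x)\le C\inf_{R_Z}\tau^c$. This proves the estimate for the maximum.

In the setting of Theorem~\ref{thm-sun}, take coordinates with $t=\prod_{i\in I}z_i$, and work where $|z_j|$ is the smallest of the $|z_i|$. There $\tau^c\asymp\tau^l\asymp\prod_{i\ne j}\xi_i$, where $\xi_i=-\log|z_i|$. The blocks are as in Section~\ref{subsec-snc}, up to errors of size $O(|z_j|)=O(|t|^{1/(n+1)})$. So \eqref{e-kernel} becomes
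\[
\rho_{t,k}\asymp\prod_{i\in I\setminus\{j\}}\big(e^{-2\xi_i}+y^{1-2k}\big)\,\xi_i^{2k}.
\]
A factor is at least $y^{-1/2}$ if $1\le\xi_i\le\frac14\log y$, and at least $\delta y^{1-2k}(\log y)^{2k}$ if $\xi_i$ is larger. It has the latter order of magnitude at $\xi_i=(k-\frac12)\log y$. The largest number of factors is $\kappa-1$, and the estimate for the minimum follows. \qed

\end{document}
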